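\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notations}[thm]{Notations}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\upshape(\roman{enumi})}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
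\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\tX}{\widetilde X}
\newcommand{\vir}{{\rm vir}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Bloch's conjecture for double and triple covers]
{Bloch's conjecture for double and triple covers of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $X$ be a smooth connected projective surface over $\C$, and let $T(X)$ be the kernel of the Albanese map $CH_0(X)_{\deg 0}\to\Alb(X)$. Mumford \cite{M} showed that $CH_0(X)$ is infinite dimensional if $X$ carries a non-zero holomorphic 2-form. By Roitman's theorems \cite{R}, \cite{R2}, $CH_0(X)$ is finite dimensional exactly if $T(X)=0$, and $T(X)$ is always uniquely divisible. Esnault, Srinivas and Viehweg \cite{ESV} extended the Albanese map, and the first of these two theorems, to singular projective varieties. Such results do not tell us when an Albanese kernel actually vanishes. The expected answer is Bloch's conjecture \cite{Bl}: a correspondence between surfaces which induces zero on holomorphic 2-forms induces zero on Albanese kernels.

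For the diagonal the conjecture says that $T(X)=0$ if $p_g(X)=0$. This was shown in \cite{BKL} for surfaces not of general type, and recently in \cite{O} for all surfaces. For $p_g>0$ the basic case is that of a dominant rational map $X\dashrightarrow Y$ with $p_g(X)=p_g(Y)$, where one expects $T(X)\cong T(Y)$. Such maps also arise in the singular setting of \cite{ESV}. If a smooth rationally connected threefold is pinched along a finite map $X\to Y$ of smooth surfaces, then $H^3(\sO)$ of the resulting threefold is the cokernel of $H^2(\sO_Y)\to H^2(\sO_X)$.

So far this case has been settled only for special surfaces. These include certain hypersurfaces with an automorphism \cite{V}, K3 surfaces with a symplectic automorphism of finite order \cite{V2}, \cite{Hu}, most elliptic surfaces and some genus two fibrations \cite{DL}, \cite{DL2}, some families of Todorov surfaces \cite{La}, \cite{Z}, and surfaces with finite dimensional motive \cite{Ki}. In this article we prove it in degrees two and three, with no assumption on the surface.

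\begin{thm1}
Let $g$ be an automorphism of order $2$ or $3$ of a smooth connected projective complex surface $X$. If $g$ acts trivially on $H^0(X,\omega_X)$, then it acts trivially on $T(X)$.
\end{thm1}

\begin{thm2}
Let $f:X\dashrightarrow Y$ be a dominant rational map of smooth connected projective complex surfaces with $p_g(X)=p_g(Y)$. Then $f_*:T(X)\to T(Y)$ is an isomorphism in each of the following cases:
\begin{enumerate}
\item $\deg f\leq 4$
\item $\deg f=2^a3^b$, and the Galois closure of $\C(X)/\C(Y)$ has a solvable Galois group
\item $Y$ is of general type and $p_g(Y)\geq 30$.
\end{enumerate}
\end{thm2}

By (iii), Bloch's conjecture holds for all dominant maps between surfaces of general type, except possibly when $X$ lies in one of finitely many families. Maps as in (iii) exist with arbitrarily large $p_g$ (see \cite{CPT}). By (i), every Todorov surface has the same Chow group of 0-cycles as its associated K3 surface. By (ii), a finite group of symplectic automorphisms acts trivially on $T(X)$ if it is generated by elements of 2-power and 3-power order.

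For $p_g=0$ both theorems are contained in \cite{O}. We prove them for $p_g>0$, without using that result. We do not prove the conjecture for automorphisms of prime order $\geq 5$ or for arbitrary correspondences.

From \cite{O} we take the idea of applying virtual localization to a moduli space of rank two sheaves, while leaving some copies of $X$ unintegrated. This gives a relation between diagonals and divisors in the Chow ring of a power of $X$. The divisors come from the summands of split sheaves. If $p_g>0$, these summands are obstructed by $H^2(\sO_X)$, and only finitely many divisor classes contribute. To overcome this we couple the rank two sheaf to a second sheaf $F$, of rank equal to the order $m$ of $g$, which is twisted by a Brauer class. Fixing the determinant of $F$ cancels the invariant part of the obstruction. By assumption this is the whole obstruction, so that a full lattice of divisor classes contributes. The virtual dimension grows like $4-m$ times the squared length of the longest class which occurs. For $m\leq 3$ this leaves room to insert a polynomial which kills all shorter classes. Our moduli stacks are variants of the master spaces of Okonek, Schmitt and Teleman \cite{OST} and of Mochizuki \cite{Mo}.

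In section 1 we show which relations on the powers of $X$ imply theorem 1. Section 2 deals with the twisted sheaves and their Quot schemes. The moduli stack is constructed in section 3, and its fixed loci are studied in section 4. We prove theorem 1 in section 5, and deduce theorem 2 in section 6.

\section{Cycles on the powers of a surface}

Until the end of section 5, $g$ is an automorphism of $X$ of order $m\in\{2,3\}$ which fixes all holomorphic 2-forms, and $\omega$ is a non-zero holomorphic 2-form. Chow groups and motives have rational coefficients.

\begin{notations}\label{not}
Let $A$ be the pullback of a very ample invertible sheaf on $X/\langle g\rangle$, and let $B$ be the pullback of a general divisor in the linear system of its $m$-th power. Then $B$ is smooth and connected. Since $T(X)$ is a birational invariant, we may replace $X$ by its blow up in four free orbits disjoint from $B$, and $A$ by its pullback. We write $g^je_i$, for $0\leq i\leq 3$ and $0\leq j<m$, for the exceptional curves. We fix an invariant ample divisor $H$ with $H\cdot e_i=1$. Slopes are taken with respect to $H$.

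Let $\Lambda$ be the $\Q$-span of the classes $e_i-g^je_i$ for $i=1,2,3$. We regard it as a subspace both of $CH^1(X)$ and of $H^2(X,\Q)$. For a divisor class $\lambda$, let $\lambda^+$ be its average under $g$, let $\lambda_\Lambda$ be its orthogonal projection to $\Lambda$, and put $\|\lambda\|^2=-\lambda_\Lambda^2$. A class on $X$ is {\em neutral} if it is orthogonal to $\Lambda$. This holds for $A$, $H$, $K_X$, $e_0$, and for all classes of codimension 0 or 2.
\end{notations}

Let $\pi^{\rm tr}\in CH^2(X\times X)$ be the projector onto the transcendental motive of $X$ \cite{KMP}. It is symmetric, it kills $CH^1(X)$, and it projects $CH_0(X)$ onto $T(X)$ and $H^*(X,\Q)$ onto the transcendental part of $H^2$. The complementary motive is finite dimensional in the sense of Kimura \cite{Ki}. The construction of $\pi^{\rm tr}$ (\cite{Sch}, \S 4, and \cite{KMP}) depends only on an ample class and on a 0-cycle of degree one. We choose both to be invariant, so that $\pi^{\rm tr}$ commutes with $g$, and we put
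$$\pi=\pi^{\rm tr}\circ\Bigl(1-\frac1m\sum_j g^j\Bigr).$$
A class in $H^2(X,\Q)$ with average zero is of type $(1,1)$, hence algebraic. So $\pi$ is a symmetric and homologically trivial projector. {\em Theorem 1 will follow from $\pi=0$.} Let $\pi_\Lambda$ be the orthogonal projector onto $\Lambda$, written as a sum of exterior products of elements of $\Lambda$. Then $\pi\pi_\Lambda=\pi_\Lambda\pi=0$.

A {\em graph} on $X^s$ is the pullback of the graph of some $g^j$ under the projection to two of the factors. A {\em twisted diagonal} is a morphism
$$\delta:X^r\longrightarrow X^k,\qquad (x_1,\ldots,x_r)\longmapsto(g^{j_1}x_{a_1},\ldots,g^{j_k}x_{a_k}),$$
in which every variable occurs at least once.

\begin{defn}\label{types}
Let $w\in CH^*(X^r)$.
\begin{enumerate}
\item $w$ is {\em small} if there are a finite dimensional Chow motive $M$ and a morphism $M\to h(X)$ such that $w$ comes from $CH^*(M^{\otimes r})$.
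\item $w$ is {\em almost invariant} if it is a sum of cycles $w_J$, for $J\subset\{1,\ldots,r\}$, where $w_J$ is supported on $C^J\times X^{J^c}$ for some curve $C\subset X$, and is invariant under the action of $g$ on each factor not in $J$.
\item $w$ has {\em direction} $\lambda$ if its cohomology class lies in $R_\lambda^{\otimes r}$. Here $R_\lambda\subset H^*(X,\Q)$ consists of the classes whose projection to $\Lambda$ lies in $\Q[g]\lambda_\Lambda$.
\end{enumerate}
We write $\sZ_\lambda\subset CH^*(X^k)$ for the span of the cycles $\delta_*w$, where $\delta$ is a twisted diagonal and where $w$ has direction $\lambda$ and is small or almost invariant.
\end{defn}

\begin{lemma}\label{closure}\
\begin{enumerate}
\item Each of the three properties in \ref{types} is preserved by sums, by intersection products, by inverse images along twisted diagonals, and by inverse and direct images along projections.
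\item Exterior products of classes on $X$ are small and almost invariant. Cycles supported on $C^r$, for a curve $C$, are small. If $P$ is an abelian variety and $\gamma_i\in CH^*(P\times X)$, then the direct image of $\prod_i\gamma_i(x_i)$ on $X^r$ is small. The projector $\pi$ is a linear combination of graphs and of a small cycle.
\item Let $w$ have direction $\lambda$ and be small or almost invariant, and let $\Gamma$ be a product of graphs. Then the direct image of $\Gamma\cdot w$ under any projection lies in $\sZ_\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Finite dimensional motives are stable under sums, summands, duals and tensor products, and they include the motives of curves and of abelian varieties \cite{Ki}. The space $R_\lambda$ is a $g$-stable subring, because products of classes in $H^1$ are orthogonal to the exceptional curves. This gives (i) and (ii). A product of graphs is the direct image, under a twisted diagonal, of an exterior product of classes of codimension 0 or 2. Hence (iii) follows from (i) and the projection formula.
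\end{proof}

Consider a presentation $\sum_i\delta_{i*}w_i$ of a cycle in $CH_k(X^k)$, where each $w_i$ has dimension $k$ and is small or almost invariant. Keep only those terms for which $\delta_i$ is an isomorphism, and project their cohomology classes to $\Sym^k\Lambda$. We call the sum the {\em symbol} of the presentation. An element of $\sZ_\lambda$ has a presentation whose symbol lies in $\Sym^k(\Q[g]\lambda_\Lambda)$.

\begin{prop}\label{criterion}
If $0\in CH_k(X^k)$ has a presentation with non-zero symbol, then $\pi=0$.
\end{prop}
\begin{proof}
Call a cycle {\em negligible} if it is a sum of cycles $\delta_*w$ with $w$ small and homologically trivial. As in \ref{closure}, this property is preserved by multiplication with graphs or with small cycles, and by inverse and direct images along projections. So it is preserved if we apply $\pi$ or $\pi_\Lambda$ in one variable.

Apply $\pi'=\pi+\pi_\Lambda$ in all $k$ variables, and consider one term $\delta_*w$, with $w\in CH_k(X^r)$. Suppose that $s$ of the $r$ variables occur only once in $\delta$; we call them single. Then
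\begin{equation}\label{count}
k\geq s+2(r-s),
\end{equation}
with equality only if each of the other variables occurs exactly twice. In the single variables we may apply the projectors directly to $w$. Expand $\pi'$ as $\pi+\pi_\Lambda$ in each of them.

Suppose first that $\pi$ is applied in some single variable. If $w$ is small, the result is negligible. If $w$ is almost invariant, the result is zero. Indeed, $\pi'$ kills invariant classes, so only those $w_J$ matter for which $J$ contains all single variables. Such a $w_J$ is a $k$-cycle on $C^s\times X^{r-s}$. By (\ref{count}) it is a combination of irreducible components of this variety, and $\pi$ kills divisors.

Suppose next that $\pi_\Lambda$ is applied in all single variables. We obtain a sum of cycles $y_1\times\cdots\times y_s\times w'$, with $y_i\in\Lambda$ and $w'\in CH_{k-s}(X^{r-s})$. By (\ref{count}), either $w'=0$, or equality holds and $w'$ is a multiple of the fundamental class. So this part is a combination of exterior products of elements of $\Lambda$ and of graphs. After applying $\pi'$ and symmetrizing, the graph of $g^j$ becomes $\frac12(g^j+g^{-j})\pi'$. Since $m\leq3$, this is a multiple of $\pi'$.

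Altogether, the symmetrization of
$$\sum_{j\geq0}(\pi')^{\times j}\times\rho_j$$
is negligible, for certain $\rho_j\in\Sym^{k-2j}\Lambda$, and $\rho_0$ is the symbol. Let $j$ be maximal with $\rho_j\neq0$. Apply $\pi$ in the first $2j$ variables, and pair the other variables with elements of $\Lambda$ on which $\rho_j$ does not vanish. We find that
$$z_j=\sum\prod\pi(x_a,x_b)\in CH^{2j}(X^{2j})$$
is negligible, where the sum runs over all partitions of the variables into pairs. As $z_0=1$ is not negligible, $j\geq1$. The trace of $\pi$ is zero. So restricting $z_j$ to $x_{2j-1}=x_{2j}$ and integrating over this variable gives $(2j-2)z_{j-1}$. Hence $z_1=\pi$ is negligible.

A homologically trivial 2-cycle on $X$ is zero, so a negligible 2-cycle on $X^2$ is small. Thus $\pi$ factors through a finite dimensional motive. Its image is then a finite dimensional motive without cohomology, and such a motive is zero \cite{Ki}.
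\end{proof}

Let $Z$ be a proper Deligne--Mumford stack, and let $\sE_1,\sE_2,\ldots$ be perfect complexes on $Z\times X$. Consider products on $Z\times X^s$ of graphs, of neutral classes, and of components of the $\ch(\sE_i)$, the last two being pulled back from one factor $X$. A class on $Z\times X^k$ is {\em tautological in the $\sE_i$} if it is a linear combination of direct images of such products under projections. Tautological classes form a ring. By the Riemann--Roch theorem this ring contains the Chern classes of the complexes $\RHom(\sE_i,g^{j*}\sE_{i'}\otimes A^\nu)$ on $Z$.

\begin{lemma}\label{egl}
Let $\sI_n$ be the universal ideal sheaf of the Hilbert scheme $X^{[n]}$. The direct image on $X^r$ of $\prod_i\ch_{d_i}(\sI_n)(x_{a_i})$ is a polynomial in the diagonals and in the Chern classes of the factors.
\end{lemma}
\begin{proof}
This is the recursion of \cite{EGL}, which takes place in the Chow ring. The nested Hilbert scheme ${\mathbb P}(\sI_{n-1})\to X^{[n-1]}\times X$ maps onto $X^{[n]}$ with degree $n$. On it one has $[\sI_n]=[\sI_{n-1}]-[\sO(1)\otimes\sO_{\rm diag}]$. The direct images of the powers of $c_1(\sO(1))$ are, up to sign, the Chern classes of $-[\sI_{n-1}]$. So $n$ drops by one, at the cost of one more factor $X$.
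\end{proof}

\section{Twisted sheaves and their Quot schemes}

We will use three facts about virtual classes.
\begin{enumerate}
\item[(V1)] The virtual class of a projective scheme depends only on the class in $K^0$ of its perfect obstruction theory \cite{Si}.
\item[(V2)] If the obstruction sheaf has a homomorphism to the structure sheaf, the virtual class is supported where this homomorphism is not surjective \cite{KL}.
\item[(V3)] Let $\G_m$ act on a proper Deligne--Mumford stack $\sM$ with an equivariant perfect obstruction theory. On each component $W$ of the fixed locus, the fixed part is a perfect obstruction theory. If the moving parts $N_W$ have global resolutions, as they will have below, then $[\sM]^\vir=\sum_W[W]^\vir/e(N_W)$ \cite{GP}, \cite{CKL}.
\end{enumerate}
We write $\ft$ for the standard character of $\G_m$, and $t=c_1(\ft)$. For an equivariant class $\Theta$ on $\sM\times X^k$, let $\Res_W\Theta$ be the coefficient of $t^{-1}$ in the direct image of $\Theta\cap[W]^\vir/e(N_W)$ on $X^k$. The direct image of $\Theta\cap[\sM]^\vir$ is a polynomial in $t$. Hence
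\begin{equation}\label{residue}
\sum_W\Res_W\Theta=0\quad\text{in }CH^*(X^k).
\end{equation}

Let $\sigma:\tX\to X$ be the cyclic cover of degree $m$ defined by $A$ and $B$, and let $h$ generate its Galois group. The surface $\tX$ is smooth and connected. The automorphism $g$ lifts, and $G=\langle g\rangle\times\langle h\rangle$ acts on $\tX$. Our assumption on $g$ gives
\begin{equation}\label{h2}
H^2(\tX,\sO_{\tX})^G=H^2(X,\sO_X).
\end{equation}
Let $\widetilde G$ be the Heisenberg group, generated by elements $g$ and $h$ of order $m$ whose commutator is central of order $m$. Let $\sC$ be the category of $\widetilde G$-equivariant coherent sheaves on $\tX$ on which the commutator acts as $e^{2\pi i/m}$. The Ext groups in $\sC$ are the invariants of the Ext groups on $\tX$, and they satisfy Serre duality with respect to $\omega_{\tX}$.

Induction from the subgroup generated by $h$ and the centre gives an exact functor
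$$I:{\rm Coh}(X)\longrightarrow\sC,\qquad IE=\bigoplus_{j=0}^{m-1}g^{j*}\sigma^*E.$$
It has the exact left adjoint $UF=\sigma_*(F\otimes\omega_{\tX/X})^h$ and the exact right adjoint $U'F=\sigma_*(F)^h$. Since $g$ permutes the eigensheaves of $h$ cyclically, $\sigma_*F=\bigoplus_jg^{j*}U'F$. Both $UIE$ and $U'IE$ are of the form $\bigoplus_jg^{j*}E\otimes A^{\nu_j}$, with integers $\nu_j$ independent of $E$.

\begin{lemma}\label{simple}
The rank of each object of $\sC$ is divisible by $m$. Hence a torsion-free object $F$ of rank $m$ is slope semistable, and every non-zero morphism from $F$ to a torsion-free object is injective.
\end{lemma}
\begin{proof}
A torsion-free object is locally free at the generic point of the irreducible ramification curve. There $h$ acts on its fibre, and $g$ permutes the $m$ eigenspaces cyclically. This proves the first assertion. For the second, note that kernels and Harder--Narasimhan filtrations lie in $\sC$.
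\end{proof}

In particular determinants lie in the smooth group scheme $\Pic^G$ of $G$-linearized invertible sheaves on $\tX$. Its tangent space is $H^1(\tX,\sO_{\tX})^G$.

\begin{lemma}\label{inv}
Let $Z$ be a proper Deligne--Mumford stack, let $\beta$ be a cycle on $Z$, and let $\sG_i$ be flat families of objects of $\sC$ over $Z$. Let $w$ be the direct image on $X^r$ of $\beta$, intersected with a product of components of the classes $\ch(U\sG_i)(x_i)$ or $\ch(U'\sG_i)(x_i)$. Then $w$ is almost invariant and has direction $0$. It is small if, over the support of $\beta$, all fibres of the $\sG_i$ are supported on a fixed curve.
\end{lemma}
\begin{proof}
Over $X-B$ the sheaves $U\sG_i$ and $g^*U\sG_i$ differ by a power of $A$, which is torsion there. So $\ch(U\sG_i)$ is the sum of its average and of a class which vanishes on $Z\times(X-B)$, and similarly for $U'$. Expanding the product shows that $w$ is almost invariant, with $C=B$. It has direction $0$ because $B$ does not meet the exceptional curves. Under the last assumption $w$ is supported on a power of a curve.
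\end{proof}

Let $\sV$ be a flat family of torsion-free objects of $\sC$ over a smooth projective variety $S$. Let $\sQ_v(\sV)$ be the projective $S$-scheme of exact sequences
$$0\longrightarrow F\longrightarrow\sV_s\longrightarrow Q\longrightarrow0$$
in $\sC$, where $Q$ is a torsion sheaf with Hilbert polynomial $v(\nu)=\chi(U'Q(\nu H))$. The group $\Ext^2_\sC(F,Q)$ is dual to $\Hom_\sC(Q,F\otimes\omega_{\tX})=0$. So $\RHom_\sC(F,Q)$ defines a relative perfect obstruction theory.

\begin{lemma}\label{cosection}
If $S$ is a point, $[\sQ_v(\sV)]^\vir$ is supported on the locus where $\sigma^*\omega$ annihilates $Q$.
\end{lemma}
\begin{proof}
As $\Ext^2_\sC(\sV,Q)=0$, the map $\Ext^1_\sC(F,Q)\to\Ext^2_\sC(Q,Q)$ is surjective. Compose it with the linear form which is Serre dual to $\sigma^*\omega\cdot{\rm id}_Q$, and apply (V2).
\end{proof}

Now let $\Pic^\lambda$ be a component of $\Pic(X)$ with numerical class $\lambda$, and let
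\begin{equation}\label{base}
S=\Pic^\lambda\times X^{[n_1]}\times X^{[n_2]},\qquad \sV=I(\sL\otimes\sI_1).
\end{equation}
Here $\sL$ is a Poincar\'e sheaf, and $\sI_1$, $\sI_2$ denote the two universal ideal sheaves. The determinant of $F$ defines a morphism $\det:\sQ_v(\sV)\to\Pic^G$.

\begin{prop}\label{quot}
Let $o$ be a point of $\Pic^G$, and let $\Phi$ be a class on $\sQ_v(\sV)\times X^k$ which is tautological in $\sL$, $\sI_1$, $\sI_2$ and $UQ$. Then the direct image of $\Phi\cdot\det^*[o]\cap[\sQ_v(\sV)]^\vir$ on $X^k$ lies in $\sZ_\lambda$.
\end{prop}
\begin{proof}
We prove this more generally for $\sQ_v(\sV)\times Z$. Here $Z$ is a product of Quot schemes of constant objects $I(\sO(-\nu_iH))$, with universal quotients $Q_i$ and with its virtual class. The class $\Phi$ may be any polynomial in
\begin{itemize}
\item classes tautological in $\sL$, $\sI_1$, $\sI_2$ and in the images of $Q$ and of the $Q_i$ under $U$ and $U'$, and
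\item Chern classes of the complexes $\RHom_\sC$ between these quotients.
\end{itemize}
The morphism $\det$ is now given by $\det\sV\otimes\det Q^{-1}\otimes\bigotimes_i\det Q_i^{-1}$.

Order the polynomials $v$ by their values at large integers. For a given coefficient of $\nu$, the constant term of $v$ is bounded below. This follows from the Bogomolov inequality for $F$ and the Hodge index theorem. So we may use induction on $v$.

For $v=0$ we have $\sQ_v(\sV)=S$. By \ref{cosection}, $[Z]^\vir$ is a combination of subvarieties $Z'$ over which all $Q_i$ are supported on one fixed curve. On $Z'$ the $\det Q_i$ are constant, so $\det^*[o]$ is pulled back from $\Pic^\lambda$. For a monomial in the generators, we can therefore integrate separately over $\Pic^\lambda$, over the two Hilbert schemes, and over $Z'$. The first integral is small of direction $\lambda$, by \ref{closure}~(ii) and the K\"unneth decomposition of $c_1(\sL)$. The next two are polynomials in graphs and neutral classes, by \ref{egl}. The last is small of direction $0$, by \ref{inv}. We conclude by \ref{closure}~(iii).

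For $v\neq0$ we add a framing, as is common in wall-crossing arguments (compare \cite{J}). Choose $\nu$ with $v(\nu)>0$, and put $\sV'=I(\sO(-\nu H))$. Let $\G_m$ act on $\sQ_v(\sV\oplus\sV')$ by scaling $\sV'$. The fixed loci are the products $\sQ_{v'}(\sV)\times\sQ_{v''}(\sV')$ with $v'+v''=v$. They carry the product virtual classes, and their normal bundles are
$$\RHom_\sC(\sV-Q',Q'')\otimes\ft+\RHom_\sC(\sV'-Q'',Q')\otimes\ft^{-1}.$$
The formulas defining $\Phi$ and $\det$ make sense on $\sQ_v(\sV\oplus\sV')\times Z$. Apply (\ref{residue}) to $t^{v(\nu)-1}\Phi\cdot\det^*[o]$. For $v''=0$ the normal bundle has rank $v(\nu)$, and $\Phi$ does not involve $t$. So this residue is the given integral, up to sign. All other residues have $v'<v$. By the adjunction between $I$ and $U'$ they are of the allowed form, with $\sQ_{v''}(\sV')$ as an additional factor of $Z$.
\end{proof}

\section{The moduli stack of pairs}

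Call a divisor $\eta=\sum_{i=1}^3\sum_jx_{ij}\,g^je_i$ {\em normalized} if $0\leq\sum_jx_{ij}<m$ for each $i$. Then $\eta=\eta^++\eta_\Lambda$, the class $\eta^+$ lies in a fixed finite set, and
$$0\leq\eta\cdot H\leq6,\qquad -(\eta^+)^2\leq4.$$
For every divisor $\lambda$ there is a normalized $\eta$ with $\eta_\Lambda=\lambda_\Lambda$. We fix a normalized $\eta$ and put
$$D=2dH+e_0,\qquad c_2=\eta\cdot(D-\eta),\qquad F_0=I(\sO(\eta)).$$
Note that $D$ is neutral and that $D\cdot H$ is odd. The large integer $d$ will be chosen independently of $\eta$. From now on we assume that
\begin{equation}\label{large}
d\geq30\quad\text{and}\quad \tfrac12D\cdot H>6+(K_X+(m-1)A)\cdot H.
\end{equation}

Let $\sN$ be the stack of torsion-free objects $F$ of $\sC$ with the Hilbert polynomial of $F_0$, together with an isomorphism $\det F\cong\det F_0$ of $G$-linearized sheaves. It is a proper Deligne--Mumford stack (compare \cite{HS}). Indeed, by \ref{simple} these objects form a bounded family, and non-zero morphisms between them are isomorphisms. Moreover they all embed in a fixed $I(\sO(\nu H))$, so that limits exist in its Quot scheme.

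\begin{defn}
Let $\sV$ be a flat family of torsion-free sheaves on $X$ over a proper Deligne--Mumford stack $S$. A {\em pair} consists of a point $s\in S$, a torsion-free sheaf $E$ of rank 2 with $\det E\cong D$ and $c_2(E)=c_2$, and homomorphisms
$$\phi:\sV_s\longrightarrow E,\qquad\epsilon:D\longrightarrow\det E.$$
In a family we require $\det E\cong D\boxtimes\sJ$ for an invertible sheaf $\sJ$ on the base, so that $\epsilon$ is a section of $\sJ$. A pair is {\em stable} if
\begin{enumerate}
\item $\phi$ has rank 2, or
\item $\epsilon\neq0$, and $2L\cdot H<D\cdot H$ for every subsheaf $L\subset E$ of rank one which contains $\im\phi$.
\end{enumerate}
The stack of stable pairs is denoted by $\sM(\sV)$.
\end{defn}

\begin{prop}\label{proper}
$\sM(\sV)$ is a proper Deligne--Mumford stack.
\end{prop}
\begin{proof}
If a saturated subsheaf $L$ destabilizes $E$, then $\sV_s\to E/L$ is non-zero. So the minimal slope of $E$ is bounded below, and the sheaves $E$ form a bounded family. Stability is open, by the usual argument with relative Quot schemes (see \cite{HL} for both points). Over a given $s$, the automorphism group of a stable pair is $\{\pm1\}$ if $\phi=0$, and it is trivial otherwise. In fact, if $\phi$ has rank one with saturated image $L$, an automorphism differs from the identity by a map $E/L\to L$, and this map is zero by the slope condition.

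For the valuative criterion, let $R$ be a discrete valuation ring mapping to $S$, and let $(E,\phi,\epsilon)$ be a stable pair over its quotient field. Let $O$ be the local ring of $X_R$ at the generic point of the closed fibre. By Langton \cite{L}, flat extensions of $E$ with torsion-free closed fibre $\bar E$ correspond to $O$-lattices $\E$ in the generic stalk of $E$. The map $\phi$ extends if and only if $\E$ contains $\E_0=\phi(\sV_O)$, and $\epsilon$ extends if and only if $\epsilon\in\det\E$.

If $\E_0$ is a lattice and $\epsilon\in\det\E_0$, then $\E_0$ is the only stable extension. Otherwise $\epsilon\neq0$, and a stable extension must satisfy $\det\E=O\epsilon$. Over all finite extensions of $R$, the lattices with this property are the rational points of the Bruhat--Tits tree of ${\rm SL}_2$. Those containing $\E_0$ form a non-empty closed subtree $\sT$. The directions at a point $\E$ correspond to the saturated subsheaves $L\subset\bar E$ of rank one. For $\E\in\sT$, the direction $L$ stays in $\sT$ if and only if $L\supset\im\bar\phi$.

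Call the direction $L$ descending if $L$ destabilizes $\bar E$. At each point at most one direction is descending. On an edge which leaves in the direction $L$, the backward direction has the slope of $\bar E/L$. As $D\cdot H$ is odd, exactly one of the two directions on each edge is descending. If $E$ is stable, then by Langton's theorem there is a point without descending direction. If $E$ is destabilized by $L$, then the directions towards the end defined by $L$ are descending. In both cases all edges are oriented towards this point or end.

A stable extension is a point of $\sT$ at which no descending direction stays in $\sT$. There is exactly one such point, namely the one nearest to the point or end just found, unless $\sT$ contains a ray towards the end $L$. This would mean that $\im\phi\subset L$, contrary to the stability of the pair.
\end{proof}

We are mainly interested in $\sM=\sM(UF)$, formed with the universal family over $\sN$. Here $\phi$ may be viewed as a morphism $F\to IE$ in $\sC$, with components $\phi_j:F\to g^{j*}\sigma^*E$. We also need $\sM'=\sM(\sO(-\nu H))$, for $\nu\gg0$.

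Both stacks are truncations of derived stacks. One takes the derived stacks of sheaves on $X$ and on $[\tX/\widetilde G]$ \cite{TV}, imposes the conditions on the determinants as derived fibre products \cite{STV}, and adds the linear stack of maps $\phi$. The tangent complex $\T$ of $\sM$ is an extension of
\begin{equation}\label{tangent}
\RHom(E,E)_0[1]\oplus\RHom_\sC(F,F)_0[1]\oplus[\sO\xrightarrow{\ \epsilon\ }\sJ]
\end{equation}
by $\RHom_\sC(F,IE)$. The index $0$ denotes the trace-free part, and the last summand sits in degrees $-1$ and $0$. For $\sM'$ the middle summand is absent, and $\RHom_\sC(F,IE)$ is replaced by $R\Gamma(E(\nu H))$. We let $\G_m$ act on both stacks by scaling $\phi$.

\begin{prop}\label{perfect}
These tangent complexes define equivariant perfect obstruction theories on $\sM$ and $\sM'$.
\end{prop}
\begin{proof}
By \cite{STV} it suffices to show that $H^2(\T)=0$ at every point. For $\sM$ this group is the cokernel of
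$$\Ext^2(E,E)_0\oplus\Ext^2_\sC(F,F)_0\longrightarrow\Ext^2_\sC(F,IE).$$
Its dual consists of the morphisms $\psi=(\psi_j):IE\to F\otimes\omega_{\tX}$ in $\sC$ for which $\psi\phi$ and all $\phi_j\psi_j$ are scalar 2-forms.

If $\phi=0$, then $E$ is stable and $IE$ is semistable, and $\psi=0$ by (\ref{large}).

Let $\phi:UF\to E$ have rank one, with saturated image $L$. The scalars $\phi_j\psi_j$ have rank at most one, so they vanish. Then $\psi\phi=\sum_j\psi_j\phi_j$ has trace zero, so it vanishes as well. By \ref{simple} the map $F\to IL$ is generically an isomorphism. Hence $\psi$ factors through $I(E/L)$. As $E/L$ has slope greater than $\frac12D\cdot H$, we get $\psi=0$ from (\ref{large}).

Finally let $\phi$ have rank two. The group $H^2(\T)$ does not depend on $\epsilon$, so we may assume $\epsilon\neq0$. By the proof of \ref{proper}, the limit of $(E,z\phi,\epsilon)$ for $z\to0$ has a map of rank at most one. The claim follows by semicontinuity.

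For $\sM'$ the dual group consists of the maps $\psi:E\to\omega_X(-\nu H)$ with $\phi\psi$ scalar, hence zero. If $\phi\neq0$ this gives $\psi=0$. If $\phi=0$, then $\psi=0$ by the stability of $E$.
\end{proof}

\section{The contributions of the fixed loci}

The only automorphisms of $F$ are scalars. So a fixed point of $\sM$ with $\phi\neq0$ and $\epsilon\neq0$ comes from a one parameter group of automorphisms of $E$ with determinant one. Thus the fixed components are of three kinds:
\begin{enumerate}
\item[(a)] $\epsilon=0$
\item[(b)] $\phi=0$
\item[(c)] $\epsilon\neq0$, $E=L_1\oplus L_2$, and $\phi$ is an injection $F\to IL_1$.
\end{enumerate}
Components of the third kind will be called {\em walls}. The {\em class} of a wall is the numerical class of $c_1(L_1)$. Let $c=4c_2(E)-c_1(E)^2$ be the equivariant discriminant on $\sM\times X$. We will apply (\ref{residue}) to
$$\Theta=t^l\,c(x_1)\cdots c(x_k),\qquad l\geq0.$$

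\begin{lemma}\label{kinda}
There is an integer $b$, independent of $\eta$ and $k$, such that $\Res_W\Theta=0$ for all $l\geq b$ and all $W$ of kind (a).
\end{lemma}
\begin{proof}
On $W$ the group acts on $E$ by scalars. So $c$ does not involve $t$, and $e(N_W)=c_1(\sJ)-2t$, where $c_1(\sJ)$ is the non-equivariant class. The residue therefore contains the factor $c_1(\sJ)^l$. We claim that there is an invertible sheaf $M$ on $\tX$, depending only on $D$ and $\det F_0$, and a nowhere vanishing section of $H^0(\tX,M)\otimes\sJ^u$ on $W$, for some $u>0$. Then $c_1(\sJ)^l=0$ for $l\geq h^0(M)$, and there are only finitely many possibilities for $\det F_0$.

For $m=2$ take the section $\det\phi_0$. For $m=3$ we may view $\wedge^2\phi_j$ as a section of $F\otimes\det F_0^{-1}\otimes g^{j*}\sigma^*D\otimes\sJ$ which generically spans the kernel of $\phi_j$. The three kernels generate a non-zero subobject of $F$, of rank three by \ref{simple}. So we can take the exterior product of these three sections. In both cases the section is first defined where $E$ and $F$ are locally free. It extends, since the complement has codimension two in every fibre.
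\end{proof}

\begin{lemma}\label{kindb}
For $W$ of kind (b), $\Res_W\Theta$ lies in the sum of the spaces $\sZ_\Sigma$, where $\Sigma$ runs through the finitely many divisors with $0\leq\Sigma\leq{\rm div}(\omega)$.
\end{lemma}
\begin{proof}
Let $\sM_0$ be the stack of stable sheaves $E$ with $\epsilon\neq0$. The locus $\phi=0$ is $\sM_0\times\sN$, with the product virtual class and with normal bundle $\RHom(UF,E)\otimes\ft$. So the integrand is tautological in $E$ and $UF$. By \ref{inv} the integrals over components of $\sN$ are almost invariant of direction $0$. In view of \ref{closure}, it remains to prove the following. If $\Phi$ is a product of components of classes $\ch(E)(x_i)$, then its integral over $[\sM_0]^\vir$ is a sum, over $\Sigma$, of polynomials in graphs, in neutral classes and in the pullbacks of $\Sigma$. We suppress the choice of a component of $\sM_0$ by summing over all of them, as only this sum enters (\ref{residue}).

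This is a form of Mochizuki's formula \cite{Mo}. Choose $\nu$ so large that $\chi=\chi(E(\nu H))>0$, and apply (\ref{residue}) to $t^{\chi-1}\Phi$ on $\sM'$. There are no components of kind (a). The locus $\phi=0$ has normal bundle $R\Gamma(E(\nu H))\otimes\ft$ of rank $\chi$, so it contributes the integral in question. On the other fixed components $E=L_1\oplus L_2$, with
$$L_1=\sO(\Sigma-\nu H)\otimes\sI_1,\qquad L_2=\sO(D-\Sigma+\nu H)\otimes\sI_2,$$
where $\Sigma$ is an effective divisor containing the subscheme defined by $\sI_1$. These components form the zero scheme of the canonical section of the tautological bundle $\sO(\Sigma)^{[n_1]}$ on $\Div(X)\times X^{[n_1]}\times X^{[n_2]}$. The fixed part of the tangent complex has the class
$$R\Gamma(\sO_\Sigma(\Sigma))-\sO(\Sigma)^{[n_1]}+T_{X^{[n_1]}}+T_{X^{[n_2]}}.$$
By (V1), the direct image of the virtual class is $[\Div(X)]^\vir\times[X^{[n_1]}\times X^{[n_2]}]$, intersected with the top Chern class of $\sO(\Sigma)^{[n_1]}$. The proof of \ref{cosection} applies to the quotients $\sO_X\to\sO_\Sigma$ (see also \cite{CK}). It shows that $[\Div(X)]^\vir$ is a combination of the points $\Sigma\leq{\rm div}(\omega)$. Over such a point the integrand is tautological in $\sO(\Sigma)$, $\sI_1$ and $\sI_2$, and we conclude by \ref{egl}.
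\end{proof}

As in this proof, $\Res_W\Theta$ for kind (b) will always stand for the contribution of the whole locus $\phi=0$. Similarly we group the walls according to the component of $\Pic(X)$ containing $\det L_1$ and to the numbers $n_i=c_2(L_i)$. On a wall, $E=L_1\otimes\ft^{-1}\oplus L_2\otimes\ft$ equivariantly, and
\begin{equation}\label{normal}
\begin{gathered}
N_W=N_+\otimes\ft^2+N_-\otimes\ft^{-2},\qquad\text{where}\\
N_+=\RHom(UF,L_2)-\RHom(L_1,L_2),\qquad N_-=-\RHom(L_2,L_1).
\end{gathered}
\end{equation}

\begin{lemma}\label{kindc}
For a wall $W$ of class $\lambda$ one has $\Res_W\Theta\in\sZ_\lambda$.
\end{lemma}
\begin{proof}
With the notation of (\ref{base}), $W$ is a $\mu_m$-gerbe over the fibre of $\det:\sQ_v(\sV)\to\Pic^G$ at $o=\det F_0$, for the appropriate $v$. By (\ref{tangent}) the fixed part of the tangent complex has the class
$$\RHom_\sC(F,Q)+T_{X^{[n_1]}}+T_{X^{[n_2]}}+R\Gamma(\sO_{\tX})^G-R\Gamma(\sO_X).$$
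By (\ref{h2}) the last two terms add up to
\begin{equation}\label{cancel}
H^1(X,\sO_X)-H^1(\tX,\sO_{\tX})^G=T_{\Pic^\lambda}-T_{\Pic^G}.
\end{equation}
So by (V1) the direct image of $[W]^\vir$ on $\sQ_v(\sV)$ is $\frac1m\det^*[o]\cap[\sQ_v(\sV)]^\vir$.

Let $F'\subset\sV$ be the universal kernel. There is an invertible sheaf $\sR$ on $W$ with
$$F=F'\otimes\sR,\qquad L_1=\sL\otimes\sI_1\otimes\sR,\qquad L_2=D\otimes\sL^{-1}\otimes\sI_2\otimes\sR^{-1}.$$
As $\det F$ is constant, $-m\,c_1(\sR)$ is the restriction of $c_1(UF')$ to a point of $X-B$. Moreover $[UF']=[U\sV]-[UQ]$. Hence $\Theta$ and the Chern classes of $N_\pm$ are tautological in $\sL$, $\sI_1$, $\sI_2$ and $UQ$, and \ref{quot} applies.
\end{proof}

\section{The proof of theorem 1}

\begin{lemma}\label{bound}
The class $\lambda$ of a wall satisfies $\|\lambda\|\leq\|\eta\|$. If equality holds, then $\lambda=\eta^++\lambda_\Lambda$, the sheaves $L_1$ and $L_2$ are invertible, and $F=IL_1$.
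\end{lemma}
\begin{proof}
Put $\lambda'=\lambda-\lambda_\Lambda$ and $\kappa(y)=y\cdot(D-y)$. Computing $c_2(E)$ we find
$$\kappa(\eta^+)+\|\eta\|^2=\kappa(\lambda')+\|\lambda\|^2+n_1+n_2.$$
We claim that $\kappa(\lambda')\geq\kappa(\eta^+)$, with equality only for $\lambda'=\eta^+$.

Let $s=\lambda\cdot H$ and $s_0=\eta\cdot H$. By stability $s\leq dH^2$. The class $c_1(Q)=m\sigma^*(\lambda^+-\eta^+)$ is effective. So $s\geq s_0$, and $s=s_0$ only if $\lambda^+=\eta^+$.

If $s>s_0$, the Hodge index theorem gives
$$\kappa(\lambda')=2ds-\bigl(\lambda'-\tfrac12e_0\bigr)^2-\tfrac14\geq2ds-\frac{s^2}{H^2}-1.$$
The right hand side increases with $s$ for $s\leq dH^2$, so it is at least $2d(s_0+1)-50$. For $d\geq30$ this exceeds $2ds_0+4\geq\kappa(\eta^+)$.

If $s=s_0$, then $y=\lambda'-\eta^+$ has average zero, and $\kappa(\lambda')-\kappa(\eta^+)=y\cdot e_0-y^2$. The integers $a_j=y\cdot g^je_0$ have sum zero. As the intersection form is negative definite on classes of average zero, $-y^2\geq\sum_ja_j^2$, and $-y^2>0$ for $y\neq0$. Hence $a_0-y^2>0$ for $y\neq0$. This proves the claim.

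So $\|\lambda\|\leq\|\eta\|$, and equality forces $\lambda'=\eta^+$ and $n_1=n_2=0$. In that case $IL_1$ has the Hilbert polynomial of $F_0$, hence $F=IL_1$.
\end{proof}

Call a wall {\em extremal} if $\|\lambda\|=\|\eta\|$. The pair with $L_1=\sO(\eta)$ and $F=F_0$ lies on an extremal wall.

\begin{lemma}\label{extremal}
One can choose $d$, independently of $\eta$ and subject to (\ref{large}), such that the following holds.
\begin{enumerate}
\item $\sM$ has the same virtual dimension $N$ along all extremal walls, and $N-(4-m)\|\eta\|^2$ is bounded independently of $\eta$.
\item Let $k+l+1=N$. There is a number $\gamma\neq0$ such that, for every connected component $W$ of an extremal wall of class $\lambda$, the cycle $\Res_W\Theta$ is small and has the projection $\gamma\,\lambda_\Lambda^k$ to $\Sym^k\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ be the identity component of the kernel of the homomorphism $\Pic(X)\to\Pic^G$, $L\mapsto\det IL$, and let $q=\dim P$. By \ref{bound}, $W$ is a $\mu_m$-gerbe over a translate of $P$. By (\ref{cancel}) its virtual class is its fundamental class. So $\Res_W\Theta$ is small, by \ref{closure}~(ii).

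In cohomology $c_1(L_1)=\lambda+\sP$, where $\sP\in H^1(P)\otimes H^1(X)$ and $\sum_jg^{j*}\sP=0$. There is no component in $H^2(P)$, because $\det IL_1$ is constant. In (\ref{normal}) we have
$$\RHom(UF,L_2)=\RHom(L_1,U'IL_2)=\sum_jR\Gamma(g^{j*}L_2\otimes L_1^{-1}\otimes A^{\nu_j}).$$
By Riemann--Roch, the terms involving $\lambda_\Lambda$ contribute
$$\tfrac12\sum_j(g^j\lambda_\Lambda+\lambda_\Lambda)^2-(2\lambda_\Lambda)^2=(4-m)\|\eta\|^2$$
to the rank of $N_W$. The remaining terms depend only on $d$ and $\eta^+$. Since $N=q+{\rm rank}\,N_W$, this proves (i). In the same way one sees that the rank of $N_-$ does not depend on $W$.

On $W$ we have $c=-(D-2\lambda-2\sP+2t)^2$. Its projection to $\Lambda$ is $8t\lambda_\Lambda$. So the projection of $\Res_W\Theta$ is $\gamma\lambda_\Lambda^k$, where $\gamma$ is the product of
\begin{equation}\label{segre}
\int_Pc_q(-N_+-N_-^\vee)
\end{equation}
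and of a non-zero factor depending only on $m$, $k$, $q$ and the ranks of $N_\pm$.

An invertible sheaf with first Chern class $y+\sP'$, where $\sP'\in H^1(P)\otimes H^1(X)$, satisfies
$$\ch R\Gamma=\chi(y)+\tfrac12\int_X\sP'^2\bigl(y-\tfrac12K_X\bigr)+\tfrac1{24}\int_X\sP'^4.$$
The class $\lambda$ is a combination of exceptional curves, so $\int_X\sP'^2\cdot g^j\lambda=0$. Hence (\ref{segre}) depends neither on $W$ nor on $\eta$. Among the classes $\ch_i(N_++N_-^\vee)$ with $i>0$, only $\ch_1$ depends on $d$. Put $\vartheta=\int_X\sP^2H$, which is the negative of an ample class on $P$. Then the coefficient of $d$ in $\ch_1$ is
$$\sum_j\int_X(g^{j*}\sP+\sP)^2H-4\vartheta-4\vartheta=(2m-8)\,\vartheta.$$
So (\ref{segre}) is a polynomial in $d$ of degree exactly $q$, and it is non-zero for large $d$.
\end{proof}

From now on $d$ is fixed. The classes $\lambda_\Lambda$, for divisors $\lambda$, form a lattice in $\Lambda_\R$. The latter is a three dimensional vector space over the field generated by $\R$ and $g$. This field is $\R$ for $m=2$, and $\C$ for $m=3$.

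\begin{lemma}\label{interpolation}
For $R\geq1$ there is a non-zero homogeneous real polynomial $p$ on $\Lambda_\R$, of degree $O(R^{3/2})$, such that
\begin{enumerate}
\item $p$ vanishes at all lattice points of length at most $R$
\item if $p(y)=0$, then $p$ vanishes on $\R[g]y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the real polynomials of degree $2n$ with $p(zy)=|z|^{2n}p(y)$ for all scalars $z$. They satisfy (ii). They form a space of dimension $\binom{2n+2}{2}$ for $m=2$, and $\binom{n+2}{2}^2$ for $m=3$. In both cases the dimension is at least $\frac14n^{2(m-1)}$, whereas (i) imposes $O(R^{3(m-1)})$ linear conditions.
\end{proof}

\begin{proof}[Proof of theorem 1]
By \cite{O} we may assume that $p_g(X)>0$. Take $R$ large, in particular larger than $\|\Sigma\|$ for all divisors $\Sigma$ in \ref{kindb}, and let $p$ be as in \ref{interpolation}. Choose a normalized $\eta$ such that $\eta_\Lambda$ is a shortest lattice point at which $p$ does not vanish. Then $\|\eta\|>R$. Put $k=2\deg p$ and $l=N-k-1$. Since $m\leq3$, we get from \ref{extremal}~(i) that
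$$l\geq R^2-O(R^{3/2}).$$
So $l\geq b$ for $R$ large, where $b$ is the integer of \ref{kinda}.

Consider the $k$-dimensional part of the relation (\ref{residue}) for $\Theta$. The components of kind (a) contribute nothing, by \ref{kinda}. For the locus $\phi=0$ and for the walls which are not extremal, we use the presentations given by \ref{kindb} and \ref{kindc}. The contribution of an extremal wall is small, and we present it with $\delta={\rm id}$. We obtain a presentation of $0\in CH_k(X^k)$. Let $\rho$ be its symbol.

View $p^2$ as the linear form on $\Sym^k\Lambda_\R$ with $y^k\mapsto p(y)^2$. By \ref{interpolation}~(ii) it vanishes on $\Sym^k(\R[g]y)$ whenever $p(y)=0$. This applies to $y=\Sigma_\Lambda$ by the choice of $R$. By \ref{bound} and the choice of $\eta$, it also applies to $y=\lambda_\Lambda$ for every wall which is not extremal. Hence by \ref{extremal}~(ii)
$$p^2(\rho)=\gamma\sum_Wp(\lambda_\Lambda)^2,$$
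where $W$ runs through the connected components of the extremal walls. The term with $\lambda=\eta$ is positive, so $\rho\neq0$.

By \ref{criterion} we get $\pi=0$. Thus every element of $T(X)\otimes\Q$ equals its average under $g$. Since $T(X)$ is torsion-free, $g$ acts trivially on $T(X)$.
\end{proof}

\section{Dominant maps}

Let a finite group $\Gamma$ act on a smooth projective surface $Z$. For a smooth projective model $Z'$ of $Z/\Gamma$, the pullback identifies $H^0(\omega_{Z'})$ with $H^0(\omega_Z)^\Gamma$. As Albanese kernels are uniquely divisible birational invariants, it also identifies $T(Z')$ with $T(Z)^\Gamma$.

\begin{proof}[Proof of theorem 2]
We begin with (ii). Every surface between $X$ and $Y$ has the same geometric genus as $X$ and $Y$, and the assumptions in (ii) pass to the intermediate extensions. So we may assume that $\C(X)/\C(Y)$ is non-trivial and has no proper intermediate field. Let $\Gamma$ be the Galois group of its Galois closure, acting on a smooth model $Z$, and let $\Gamma_0$ be the subgroup corresponding to $X$.

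Since $\Gamma$ is solvable and acts faithfully and primitively on $\Gamma/\Gamma_0$, we have $\Gamma=V\rtimes\Gamma_0$, where $V$ is an elementary abelian $m$-group of order $\deg f$. Hence $m\in\{2,3\}$. For a character $\chi$ of $V$, let $\Gamma_\chi\subset\Gamma_0$ be its stabilizer. Extend $\chi$ to $V\rtimes\Gamma_\chi$, trivially on $\Gamma_\chi$. The permutation representation $\C[\Gamma/\Gamma_0]$ is the sum of the representations induced from these characters, one for each $\Gamma_0$-orbit. So a complex representation $M$ of $\Gamma$ satisfies $M^{\Gamma_0}=M^\Gamma$ if and only if
\begin{equation}\label{char}
\Hom_{V\rtimes\Gamma_\chi}(\chi,M)=0\quad\text{for all }\chi\neq1.
\end{equation}
By assumption this holds for $M=H^0(\omega_Z)$.

For $\chi\neq1$, the cyclic group $(V\rtimes\Gamma_\chi)/\ker\chi$ of order $m$ acts on a smooth model of $Z/\ker\chi$. Its non-trivial characters are the non-trivial powers of $\chi$, and these have the same stabilizer as $\chi$. By (\ref{char}) it acts trivially on 2-forms. By theorem 1 it acts trivially on the Albanese kernel. So (\ref{char}) holds for $M=T(Z)\otimes\C$ as well, and $f^*:T(Y)\to T(X)$ is an isomorphism. Since $f_*f^*$ is multiplication by $\deg f$, the map $f_*$ is an isomorphism too.

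Case (i) is a special case of (ii), because the symmetric group on four letters is solvable.

In case (iii) write $p_g=p_g(X)=p_g(Y)$, and let $\vol$ denote the number $K^2$ of the minimal model. The inequalities of Noether and of Bogomolov--Miyaoka--Yau give
$$\deg f\cdot(2p_g-4)\leq\deg f\cdot\vol(Y)\leq\vol(X)\leq9\chi(\sO_X)\leq9(p_g+1).$$
For $p_g\geq30$ this forces $\deg f\leq4$, and (i) applies.
\end{proof}

\end{document}
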